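\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\sech}{\operatorname{sech}}

\title{Overhanging and touching deep capillary solitary water waves with constant vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two-dimensional gravity-capillary solitary waves with constant vorticity in infinite depth. We construct continuous paths of solitary waves that start from the flat surface, overturn, and end in a smooth wave whose surface touches itself and traps a bubble of air. The velocity of the last wave can be prescribed in an explicit interval. The proof does not use monotonicity of the profile. It rests on a count of troughs that is invariant under continuation, and on an a priori estimate which shows that the height of a wave controls all its derivatives.
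\end{abstract}

\maketitle

\section{Introduction}

This article concerns solitary waves on a two-dimensional inviscid fluid of infinite depth, with gravity $g>0$, surface tension $\sigma>0$ and constant vorticity $\gamma$. In the frame of a wave with velocity $c$, the fluid fills a domain $\Omega$ below a curve $\Gamma$ that tends to the level $y=0$ at both ends. The velocity field is $(\psi_y,-\psi_x)$, where
\begin{equation}\label{Euler}
\left\{\begin{aligned}
&\Delta\psi=\gamma &&\text{in }\Omega,\\
&\psi=0,\qquad \tfrac12|\nabla\psi|^2+gy-\sigma\kappa=\tfrac12c^2&&\text{on }\Gamma,\\
&\nabla\psi-(0,c+\gamma y)\to0&&\text{at infinity}.
\end{aligned}\right.
\end{equation}
Here $\kappa$ is the curvature of $\Gamma$, counted positive in a trough. The problem is invariant under $(\psi,c,\gamma)\mapsto(-\psi,-c,-\gamma)$. Measuring lengths in units of $l$ and velocities in units of $v$ changes the parameters by
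\begin{equation}\label{Scaling}
(g,\sigma,\gamma,c)\mapsto\big(gl/v^2,\ \sigma/(lv^2),\ \gamma l/v,\ c/v\big).
\end{equation}

We use holomorphic coordinates, which do not require $\Gamma$ to be a graph. Thus $\Omega$ is the image of $\HH=\{\zeta=\alpha+i\beta:\beta<0\}$ under a holomorphic map $Z=\zeta+W$, where $W$ vanishes at infinity. This map is determined by the profile $U=\Im W|_\R$, and $Z'=1+|D|U+iU_\alpha$ on $\R$. We write $X=\Re Z$ and $Z'=re^{i\theta}$, with $\theta\to0$ at infinity. The profile solves the Babenko equation of Rowan and Wan \cite{RW}:
\begin{equation}\label{Babenko}
\begin{aligned}
&(g+c\gamma-c^2|D|)U-\sigma(\sin\theta)_\alpha+\sigma|D|(\cos\theta-1)+gU|D|U+\tfrac g2|D|U^2\\
&\qquad+\tfrac{\gamma^2}2\big(U^2-U|D|U^2+U^2|D|U+\tfrac13|D|U^3\big)=0.
\end{aligned}
\end{equation}

\begin{definition}
A solitary wave is a real solution $U\in H^2(\R)$ of \eqref{Babenko} with $Z'\ne0$ on $\overline\HH$. It is embedded if $Z$ is injective on $\R$, univalent if $Z$ is injective on $\HH$, and touching if it is univalent but not embedded. It is overhanging if $X_\alpha<0$ somewhere on $\R$.
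\end{definition}

By the argument principle, embedded waves are univalent. We will see in Section \ref{s:Flow} that univalent waves give smooth solutions of \eqref{Euler}.

For $\gamma=0$, there are no deep solitary waves under gravity alone or under surface tension alone; see Hur \cite{Hur} and Ifrim-Tataru \cite{IT}. With both forces, small solitary waves were constructed by Iooss-Kirrmann \cite{IK}, Buffoni \cite{Buffoni} and Groves-Wahl\'en \cite{GW}. For $\gamma\neq0$, Rowan and Wan constructed small pure gravity solitary waves in \cite{RWg} and small capillary solitary waves in \cite{RW}. Small pure capillary solitary waves with constant vorticity in finite depth were found by Hsiao-Liang-To-Zhang \cite{HLTZ}.

These results leave open what happens at large amplitude. The expected picture goes back to the computations of Longuet-Higgins \cite{LH1,LH2} for $\gamma=0$: a solitary wave of depression steepens, its sides overhang, and they finally meet and enclose a bubble of air. Table \ref{Table} lists the main rigorous constructions of overhanging waves with constant vorticity, zero included.

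\begin{table}[htb]
\caption{Existence of overhanging waves with constant vorticity}\label{Table}
\begin{tabular}{|c|c|c|c|}
\hline \textbf{Wave}&\textbf{Depth}&\textbf{Method}&\textbf{Reference}\\
\hline Periodic&Infinite&Explicit solutions and perturbation&\cite{Crapper,AAW,CEG,HuW}\\
\hline Periodic&Finite&Computer-assisted continuation&\cite{CH}\\
\hline Solitary&Finite&Gluing at small gravity&\cite{DPMW}\\
\hline Solitary&Infinite&Global continuation&Theorem \ref{t:Main}\\
\hline
\end{tabular}
\end{table}

The closest results are those of D\'avila-del Pino-Musso-Wheeler \cite{DPMW} and Cadiot-Haziot \cite{CH}, both for pure gravity waves in finite depth. The first paper attaches a rotating disk to a strip by a thin neck. The second follows one branch of periodic waves, at one choice of the parameters, from the flat surface to self-intersection. Global branches of solitary waves in finite depth that are allowed to overhang were obtained by Haziot-Wheeler \cite{HaW} and Chu-Wang-Zhang \cite{CWZ}, without deciding whether they do. To our knowledge, neither an overhanging nor a touching solitary wave was known for \eqref{Euler}.

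To see where our waves come from, we linearize \eqref{Babenko} at zero. This gives the operator
\[
L(D)=g+c\gamma-c^2|D|+\sigma|D|^2,
\]
which is invertible when $c^4<4\sigma(g+c\gamma)$. The waves of \cite{RW} are wave packets that bifurcate at the boundary of this region. One critical velocity is set aside there, namely $c=0$ when $g=0$. Near this point, and for $c\gamma\ge0$, the Babenko equation is approximated by the stationary KdV equation $(g+c\gamma)U-\sigma U_{\alpha\alpha}+\frac12\gamma^2U^2=0$. Our main theorem follows the resulting waves until they touch themselves.

\begin{theorem}\label{t:Main}
Let $\sigma>0$, $\gamma>0$ and $0\le c_0\le\frac13(\sigma\gamma)^{1/3}$. There is a continuous path
\[
[0,1]\ni\tau\mapsto(g_\tau,U_\tau)\in[0,\infty)\times H^2(\R),\qquad (g_0,U_0)=(0,0),
\]
such that for $\tau>0$ we have $g_\tau>0$, and $U_\tau$ is a nonzero even $H^\infty$ solitary wave with gravity $g_\tau$ and velocity $\min\{c_0,g_\tau/\gamma\}$. Moreover:
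\begin{enumerate}
\item As $\tau\to0$, with $a=g+c\gamma$ and uniformly in $\alpha$,
\[
U_\tau(\alpha)=-\frac{3a}{\gamma^2}\sech^2\Big(\frac\alpha2\sqrt{\frac a\sigma}\Big)+o(a).
\]
\item The wave $U_\tau$ is embedded for all $0<\tau<1$. It is overhanging for all $\tau$ close to $1$.
\item The wave $U_1$ is touching. Its surface meets itself tangentially and encloses a bubble of air of positive area.
\item Every overhanging wave on the path, including $U_1$, has velocity $c_0$.
\end{enumerate}
\end{theorem}

The scaling \eqref{Scaling} preserves $c^3/(\sigma\gamma)$ and acts transitively on the pairs $(g,\sigma)$. So these waves exist for any given fluid.

\begin{corollary}
Let $g,\sigma>0$ and $0\le\lambda\le\frac13$. For some $\gamma>0$ there is an embedded overhanging solitary wave with velocity $\lambda(\sigma\gamma)^{1/3}$. For some $\gamma>0$ there is also a touching solitary wave with velocity $\lambda(\sigma\gamma)^{1/3}$.
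\end{corollary}

The following estimate is used in the proof. It needs no symmetry, it includes the irrotational case, and it is uniform as the surface approaches self-contact.

\begin{theorem}\label{t:Apriori}
Let $\sigma=1$ and $M\ge1$. Let $U$ be an embedded solitary wave with $M^{-1}\le g\le M$ and $|c|,|\gamma|,\|U\|_{L^\infty}\le M$. Then
\[
\sup_\Gamma|\nabla\psi|\le C,\qquad C^{-1}\le|Z'|\le C\ \text{ on }\overline\HH,\qquad \|U\|_{C^k}\le C_k\quad(k\ge1),
\]
with constants that depend only on $M$ and $k$.
\end{theorem}

\begin{remark}
The scope of Theorem \ref{t:Main} is as follows.
\begin{enumerate}
\item The proof needs $\gamma\neq0$. The existence of the irrotational limiting wave of \cite{LH2} remains open.
\item We do not determine the number or the position of the contact points of $U_1$. Nor do we claim that the path is connected to the wave packets of \cite{RW}.
\item We have not tried to optimize the constant $\frac13$.
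\end{enumerate}
\end{remark}

The main difficulty in continuing solitary waves is that they may split or spread out indefinitely. For gravity waves this is usually controlled through the monotonicity of the profile; see for instance \cite{CWW,HaW}. The maximum principle behind that monotonicity is not available with surface tension. We replace it with the following observation. At a horizontal point of $\Gamma$ below the critical level $y=-c/\gamma$, the fluid velocity cannot lie in a certain interval, and the points on one side of this interval are nondegenerate troughs. We call them fast troughs. Their number is constant along any path of waves, and a wave that splits or spreads would have to acquire a second one.

The forbidden interval comes from a harmonic flow force function. Flow force functions were introduced for gravity waves by Basu \cite{Basu}, and they were combined with the maximum principle by Kozlov-Lokharu-Wheeler \cite{KLW} and Lokharu \cite{Lokharu}. The passage from the Babenko equation to the Bernoulli law is a variant of the Riemann-Hilbert argument in \cite{BDT,CSV}.

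In Section \ref{s:Flow} we derive the identities that we need from the Babenko equation. Section \ref{s:Apriori} proves Theorem \ref{t:Apriori}, and Section \ref{s:Fast} introduces fast troughs. We then study the waves with exactly one fast trough. Section \ref{s:Small} classifies them for small $g$, and Section \ref{s:Compact} shows that the remaining ones form a precompact set. Theorem \ref{t:Main} is proved in Section \ref{s:Global}.

\section{The Babenko equation and the flow force function}\label{s:Flow}

We identify a bounded real function $f$ on $\R$ with its harmonic extension $f(\alpha-is)=P_s*f(\alpha)$, where $P_s(\alpha)=s/(\pi(\alpha^2+s^2))$. The function $\cD f=f_\beta+if_\alpha$ is holomorphic, and $\cD f=|D|f+if_\alpha$ on $\R$. In particular $Z'=1+\cD U$. We have
\begin{equation}\label{Kernel}
|\cD f(\alpha-is)|\le\frac{P_s*|f|(\alpha)}s,\qquad
|D|f(\alpha)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{f(\alpha)-f(\alpha')}{(\alpha-\alpha')^2}\,d\alpha'.
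\end{equation}
Thus $|D|f>0$ at a global maximum of a nonconstant smooth $f$. Set
\[
b=\frac{c^2}{2g},\qquad\Psi(y)=cy+\frac\gamma2y^2,\qquad G(y)=\frac{g+c\gamma}2y^2+\frac{\gamma^2}6y^3,
\]
so that $G'(y)=g(y-b)+\frac12\Psi'(y)^2$. For a solitary wave we define on $\R$
\[
p=c+\gamma U,\quad h=\Psi(U),\quad q=\frac{pX_\alpha-|D|h}r,\quad\kappa=\frac{\theta_\alpha}r,\quad S=G(U)-\sigma(1-\cos\theta).
\]
The harmonic extension of $S$ is the flow force function. Expanding the products shows that \eqref{Babenko} is the same as
\begin{equation}\label{BabenkoS}
|D|S=p|D|h-G'(U)X_\alpha+\sigma(\sin\theta)_\alpha.
\end{equation}
By \eqref{Kernel}, with $d=U(\alpha)-U(\alpha')$, it is also the same as
\begin{equation}\label{BabenkoD}
G'(U)+\frac1{2\pi}\int\frac{d^2(g+\frac13\gamma^2d)}{(\alpha-\alpha')^2}\,d\alpha'
=\sigma(\sin\theta)_\alpha+|D|\big(c^2U-gU^2+\sigma(1-\cos\theta)\big).
\end{equation}

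\begin{lemma}
Every solitary wave lies in $H^\infty$ and satisfies $U\le b$, $\int S\,d\alpha=0$, and
\begin{align}
\sigma\kappa&=g(U-b)+\tfrac12q^2&&\text{on }\R,\label{Bernoulli}\\
2Z'\cD S&=(\cD h)^2&&\text{on }\overline\HH,\label{FlowForce}\\
|S(\alpha-is)|&\le\int_s^\infty t^{-2}\big(P_t*|h|(\alpha)\big)^2dt&&\text{for }s\ge2\|U\|_{L^\infty}.\label{SDecay}
\end{align}
\end{lemma}

\begin{proof}
On $\R$ we have $\cD h=pZ'-rq$, and \eqref{BabenkoS} gives $\cD S=p(pX_\alpha-rq)+(\sigma\kappa-G'(U))\overline{Z'}$. Since $2X_\alpha Z'=(Z')^2+r^2$, it follows that
\[
Z'\cD S-\tfrac12(\cD h)^2=r^2\big(\sigma\kappa-g(U-b)-\tfrac12q^2\big).
\]
The left side belongs to the $L^2$ Hardy space of $\HH$, and the right side is real. Hence both vanish. If $U\in H^k$ with $k\geq2$, then \eqref{Bernoulli} gives $\theta_\alpha\in H^{k-1}$, so $\log Z'\in H^k$ and $U\in H^{k+1}$. At a positive global maximum of $U$ we have $X_\alpha\ge1$, hence $\kappa\le0$ and $U\le b$.

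For $s\ge2\|U\|_{L^\infty}$ we have $|Z'(\alpha-is)|\ge\frac12$. Integrating \eqref{FlowForce} vertically and using \eqref{Kernel} gives \eqref{SDecay}. As $h\in L^2$, we get $S(-is)=O(s^{-2})$. Since $S\in L^1$, we conclude that $\int S\,d\alpha=\lim_{s\to\infty}\pi sS(-is)=0$.
\end{proof}

If $U$ is univalent, we regard harmonic extensions also as functions on $\Omega=Z(\HH)$. Then $\psi=\Psi(y)-h$ vanishes on $\Gamma=Z(\R)$ and has outer normal derivative $q$. By \eqref{Bernoulli}, it solves \eqref{Euler}.

\begin{lemma}\label{l:Slope}
If $\frac g2(b-\inf U)^2<\sigma$, then $|\theta|<\frac\pi2$ and $\sigma(1-\cos\theta)\le\frac g2(b-U)^2$.
\end{lemma}

\begin{proof}
By \eqref{Bernoulli}, the function $\sigma\cos\theta+\frac g2(b-U)^2$ has derivative $-\frac12q^2r\sin\theta$. On a maximal interval where $\theta<0$, it is at least $\sigma$ at the left end (possibly $-\infty$), and it is nondecreasing as long as $\theta\ge-\frac\pi2$. Hence $\theta$ never reaches $-\frac\pi2$, and the bound holds. Where $\theta>0$, we argue from the right end.
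\end{proof}

\begin{lemma}\label{l:Energy}
For a solitary wave, let $\phi=\sqrt{Z'}-1$ and $K=\int U|D|U\,d\alpha$. Then
\begin{equation}\label{Energy}
\sigma\|\phi\|_{L^2}^2+\frac{3g}2\int U^2X_\alpha\,d\alpha+\gamma\int\Big(\frac32c+\frac23\gamma U\Big)U^2\,d\alpha\le c^2K.
\end{equation}
If the wave is univalent, then $\int U^2X_\alpha\,d\alpha\ge0$.
\end{lemma}

\begin{proof}
Multiply \eqref{Babenko} by $U$ and integrate. The capillary terms give $\sigma\int(r-X_\alpha)+\sigma\int(1-\cos\theta)$. Since $\phi$ is in the Hardy space, $\int\phi^2=0$, and so $\int(r-X_\alpha)=2\int(\Im\phi)^2=\|\phi\|_{L^2}^2$. Also $\sigma\int(1-\cos\theta)=\int G(U)$, because $\int S=0$. The three cubic terms with the factor $\gamma^2$, written as in \eqref{BabenkoD}, give $\frac{\gamma^2}{12\pi}\iint d^4(\alpha-\alpha')^{-2}\ge0$. Dropping them leaves \eqref{Energy}.

If the wave is embedded, almost every vertical line crosses $\Gamma$ at heights $y_1<\dots<y_{2j+1}$, with alternating signs of $X_\alpha$. The sum $y_1^2-y_2^2+\dots+y_{2j+1}^2$ is the integral of $2|y|$ over the part of the line where $\Omega$ differs from $\{y<0\}$. Integrating in $x$ gives $\int U^2X_\alpha\ge0$. For a univalent wave, apply this to the simple curves $Z(\R-i\epsilon)+i\epsilon$ and let $\epsilon\to0$.
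\end{proof}

\section{A priori estimates}\label{s:Apriori}

In this section we prove Theorem \ref{t:Apriori}. Constants $C$ depend only on $M$, $B_t(z)$ is a disk, and $d\ell$ is arclength. We extend $\psi$ by zero outside $\Omega$, so that $\Delta\psi=\gamma\mathbf 1_\Omega-q\,d\ell|_\Gamma$ and $\Delta|\psi|\ge-M$. Note that $\kappa\ge-C$ by \eqref{Bernoulli}.

We use three classical estimates. For the first two, see \cite{GM}.
\begin{enumerate}
\item[(a)] (Koebe) If $Z$ is univalent on $\HH$, then $|Z''/Z'|\le C/|\beta|$.
\item[(b)] (Beurling) If $\Omega$ is simply connected and $z_0\in\partial\Omega$, then the harmonic measure of $\partial B_\rho(z_0)$ in $\Omega\cap B_\rho(z_0)$, seen from $z$, is at most $C(|z-z_0|/\rho)^{1/2}$.
\item[(c)] (Barrier) Suppose that $|\kappa|\le1/(10t)$ on $\Gamma$, and let $z_0\in\Gamma$. The arc of $\Gamma\cap B_t(z_0)$ through $z_0$ cuts this disk in two. Let $v\ge0$ be continuous on the closed part on the fluid side, with $v=0$ on the arc and $\Delta v\ge-M$. Then $|\partial_nv(z_0)|\le C(t^{-1}\sup v+t)$.
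\end{enumerate}
Estimate (c) follows by comparison with a radial function outside a tangent disk of radius $t/4$. It is unaffected by other arcs of $\Gamma$ that pass nearby.

\subsection{The length of the surface}

\begin{lemma}\label{l:Length}
For every point $z_0$ of the plane and every $0<t\le1$,
\[
\int_{\Gamma\cap B_t(z_0)}d\ell\le Ct,\qquad\int_{\Gamma\cap B_1(z_0)}q^2\,d\ell\le C.
\]
\end{lemma}

\begin{proof}
We have $|h|+|S|\le C$, and $|\psi|\le C$ for $y\ge-M-5$. Since $\psi=0$ on $\Gamma$, Caccioppoli's inequality bounds $\nabla\psi$, and hence $\nabla h$, in $L^2(\Omega\cap B)$ for unit disks $B$ that meet $\{y\ge-M-2\}$. By \eqref{FlowForce}, $|\nabla S|=\frac12|\nabla h|^2$ in $\Omega$.

Let $\chi$ be a smooth cutoff supported in $\{|x-\Re z_0|\le3,\ |y|\le M+1\}$. We take it independent of $y$ for $|y|\le M$, and equal to one there if $|x-\Re z_0|\le2$. The outer normal is $n=(-\sin\theta,\cos\theta)$, and $\cos\theta=1-G(y)+S$ on $\Gamma$. Hence
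\[
\int_\Gamma\chi\cos^2\theta\,d\ell=\iint_\Omega\partial_y\big(\chi(1-G+S)\big)\le C.
\]
This holds for all horizontal translates of $\chi$. Next, the vector field
\[
\mathbf T=\psi_y\nabla\psi+\big(0,\ g(y-b)-\tfrac12|\nabla\psi|^2-\gamma\psi\big)
\]
satisfies
\begin{equation}\label{Vertical}
\operatorname{div}\mathbf T=g\ \text{ in }\Omega,\qquad\mathbf T\cdot n=\kappa\cos\theta=\partial_\ell\sin\theta\ \text{ on }\Gamma.
\end{equation}
We apply the divergence theorem to $y\chi^2\mathbf T$ and integrate by parts along $\Gamma$. This gives
\[
\int_\Gamma\chi^2\sin^2\theta\,d\ell\le C+2\int_\Gamma|y\chi\chi_x\sin\theta\cos\theta|\,d\ell .
\]
By Cauchy-Schwarz and the previous bound, $\Gamma\cap B_2(z_0)$ has length at most $C$.

By the coarea formula and Sard's theorem, some circle $\partial B_\rho(z_0)$ with $1<\rho<2$ meets $\Gamma$ transversally in at most $C$ points. Each arc of $\Gamma\cap B_\rho(z_0)$ forms a Jordan curve with an arc of this circle. By the theorem of turning tangents, $|\int\kappa\,d\ell|\le6\pi$ on each arc. Now \eqref{Bernoulli} bounds $\int q^2\,d\ell$ and $\int|\kappa|\,d\ell$ over $\Gamma\cap B_\rho(z_0)$. This set is therefore a union of at most $C$ arcs on each of which $\theta$ varies by at most $1$. Each of them has length at most $Ct$ in $B_t(z_0)$.
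\end{proof}

\subsection{The curvature}

\begin{lemma}\label{l:Curvature}
We have $|q|+|\kappa|\le C$.
\end{lemma}

\begin{proof}
Fix $z_0\in\Gamma$ and put $m(t)=t^{-1/2}\sup_{B_t(z_0)}|\psi|$. For $j\ge0$, let $\Gamma_j$ be the part of $\Gamma$ where $2^{-j-1}\le|z-z_0|<2^{-j}$, and let $\epsilon_j=\|q\|_{L^2(\Gamma_j)}$. By Lemma \ref{l:Length}, $\sum\epsilon_j^2\le C$, and the logarithmic potential of $(\Delta\psi)|_{B_1(z_0)}$ is bounded on $B_1(z_0)$. It differs from $\psi$ there by a bounded harmonic function. So for $k\ge1$ and $|z-z_0|\le2^{-k}$,
\[
|\psi(z)|\le C2^{-k}+\sum_{j\geq0}\int_{\Gamma_j}\Big|\log\frac{|z-z'|}{|z_0-z'|}\Big|\,|q(z')|\,d\ell(z').
\]
By the length bound, the norm of the logarithm in $L^2(\Gamma_j)$ is at most $C2^{j-k}2^{-j/2}$ for $j\le k-2$, and at most $C(1+|j-k|)2^{-j/2}$ otherwise. Thus
\[
m(2^{-k})\le C2^{-k/2}+C\sum_j2^{-|j-k|/3}\epsilon_j,\qquad\text{so that}\qquad\sum_{k\ge1}m(2^{-k})^2\le C.
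\]

The function $|\psi|+\frac M4|z-z_0|^2$ is subharmonic and equals $\frac M4|z-z_0|^2$ on $\Gamma$. By Beurling's estimate, for $z\in B_t(z_0)$,
\[
|\psi(z)|\le C|z-z_0|^{1/2}\Big(m(t)+\int_0^t\rho^{1/2}\,d\rho\Big).
\]
Hence $m(t')\le C(m(t)+t^{3/2})$ for $t'\le t$. Squaring and summing over the dyadic $t\in[t',\frac12]$ gives $m(t')\le C|\log t'|^{-1/2}$.

Suppose that $\bar q=\sup|q|$ is large. Since $q\to c$ at infinity, it is attained at some $z_0$, and $|\kappa|\le\bar q^2$ on $\Gamma$. The barrier estimate for $|\psi|$ with $t=1/(10\bar q^2)$ gives $\bar q\le C\bar q(\log\bar q)^{-1/2}+C$. Hence $\bar q\le C$.
\end{proof}

The holomorphic function $\cD h/Z'$ has boundary values $p-qe^{-i\theta}$. Therefore $\nabla h$ and $\nabla S$ are bounded by $C$ in $\Omega$, and so are $\nabla\psi$ and $\mathbf T$ for $y\ge-M-2$.

\subsection{The conformal map}

We show that a large value of $r$ would produce a drop hanging from a thin neck, and that such a neck curves the wrong way.

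\begin{lemma}\label{l:Neck}
We have $r\le C$.
\end{lemma}

\begin{proof}
Suppose that $N=\max r\to\infty$ along a sequence of waves, and translate the maximum to $\alpha=0$. The function $f=Z''/Z'$ has imaginary part $r\kappa$ on $\R$. So $|\Im f|\le CN$ and $|f'|\le CN/|\beta|$ in $\HH$. With Koebe's estimate at $\beta=-1/N$, this gives
\begin{equation}\label{LogBound}
|Z''/Z'|\le CN\big(1+|\log(N|\beta|)|\big),\qquad-1/N<\beta<0.
\end{equation}
In particular $|Z'(-i/(2N))|\ge N/C$.

Let $A(R)$ be the area of $Z(\HH\cap B_R(0))$, and let $\Lambda(R)$ be the length of the crosscut $Z(\HH\cap\partial B_R(0))$. Then $\Lambda^2\le\pi RA'$, and $A(1/N)\ge1/C$ by the mean value inequality. Write $\theta_\pm=\theta(\pm R)$. Integrating \eqref{Vertical}, and using that $S-G(y)$ has bounded gradient along the crosscut, we get for $R\le2$
\begin{equation}\label{Balance}
|gA-(\sin\theta_+-\sin\theta_-)|+|\cos\theta_+-\cos\theta_-|\le C\Lambda.
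\end{equation}
Thus $(gA-2)_+^2\le CA'$ on $[1,2]$, which forces $A(1)\le C$. Then $\int_{1/N}^1\Lambda^2\,dR/R\le C$. So we can choose $R\in(1/N,1)$ with $\epsilon:=\Lambda(R)\le C(\log N)^{-1/2}\to0$.

By \eqref{Balance}, $\sin\theta_+-\sin\theta_-\ge1/C$. Since $|\kappa|\le C$ and $\Gamma$ is simple, there is a fixed small $\delta>0$ such that the arcs of length $2\delta$ centered at $Z(\pm R)$ are disjoint. Their centers are at distance at most $\epsilon$, so their tangent lines there are parallel up to $o(1)$. The tangent vectors are not close, so they are opposite up to $o(1)$. Now \eqref{Balance} gives $e^{i\theta_\pm}\to\pm i$.

Let $y_0=U(R)$. The two arcs contain graphs $x=f_\pm(y)$ over $|y-y_0|\le\delta/2$. The first has the fluid on its right, and the second has the fluid on its left. They are joined by a short crosscut in the fluid, so the width $w=f_--f_+$ is positive. Moreover $w(y_0)\le C\epsilon$, and
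\[
w''=\kappa_+(1+f_+'^2)^{3/2}+\kappa_-(1+f_-'^2)^{3/2},
\]
where $\kappa_\pm$ are the curvatures of the two arcs. Let $0<t\le\delta/4$ be small. Since $w>0$ and $|w''|\le C$, we have $w\le C(t^2+\epsilon)$ for $|y-y_0|\le2t$.

Between the graphs, $|\psi|\le Cw$. Apply the barrier estimate to the function that equals $|\psi|$ between the graphs and zero elsewhere. It gives $|q|\le C(t+\epsilon/t)$ on both graphs for $|y-y_0|\le t$. Also $y_0+\delta/2\le b$, because $U\le b$. If we fix $t$ small and then take $\epsilon$ small, \eqref{Bernoulli} gives $\kappa_\pm\le-g\delta/8$ for $|y-y_0|\le t$. Therefore
\[
0<w(y_0+t)+w(y_0-t)\le C\epsilon-g\delta t^2/4,
\]
which is false for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Apriori}]
The function $-\Im Z^{-1}$, extended by zero, is subharmonic. It is at most $M-y$ in $\Omega$, and its gradient has length $1/r$ on $\Gamma$. The barrier estimate gives $1/r\le C$. By Lemma \ref{l:Neck} and the maximum principle, $C^{-1}\le|Z'|\le C$ on $\overline\HH$.

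Now \eqref{LogBound} holds with $N$ replaced by a constant, so $Z'$ is bounded in $C^{0,1/2}$. If $Z'$ is bounded in $C^{k,1/2}$, then so are $q$ and, by \eqref{Bernoulli}, $\theta_\alpha$. Schauder estimates for $\log Z'$ then bound $Z'$ in $C^{k+1,1/2}$. With Lemma \ref{l:Curvature}, this proves the theorem.
\end{proof}

Suppose that a sequence of waves $U_n$ satisfies the hypotheses of Theorem \ref{t:Apriori} with one $M$. For any $\alpha_n$, a subsequence of $U_n(\cdot+\alpha_n)$ converges locally with all derivatives, and the parameters converge. We call the limit a \emph{limit wave}. It need not decay. The harmonic extensions also converge locally on $\overline\HH$. Hence a limit wave satisfies $U\le b$, \eqref{Bernoulli}--\eqref{SDecay}, and the bounds of Theorem \ref{t:Apriori}. Its map $Z$, defined up to a real constant, is univalent by Hurwitz's theorem.

\section{Counting fast troughs}\label{s:Fast}

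From now on we use \eqref{Scaling} to set
\begin{equation}\label{Parameters}
\sigma=\gamma=1,\qquad g>0,\qquad c=\min\{c_0,g\},\qquad 0\le c_0\le\tfrac13,
\end{equation}
with $c_0$ fixed. Then $b\le c/2$. In this section, a wave is either a solitary wave or a limit wave. A point of $\R$ is \emph{horizontal} if $e^{i\theta}=1$ there. Where $p<0$, we define
\[
q_*=\frac{2g(b-U)}p=\frac\mu p-2g,\qquad\mu=c^2+2gc.
\]
The next lemma gives the forbidden interval of velocities.

\begin{lemma}\label{l:Gap}
At a horizontal point of a nonconstant wave where $p<0$, we have
\[
(q-p)(q-q_*)>0.
\]
\end{lemma}

\begin{proof}
Let $y_1$ be the height of the point, and let $p,q,q_*,r$ denote the values there. Put $k=G'(y_1)/p=\frac12(p-q_*)$. The cubic $\Phi=G-k\Psi$ has $\Phi'(y_1)=0$ and $\Phi''(y_1)=\frac12(p+\mu/p)$. Therefore
\[
\Phi(y)-\Phi(y_1)=\frac16(y-y_1)^2\Big(c+y+\frac p2+\frac{3\mu}{2p}\Big).
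\]
The last factor is negative for $y\le b$. Indeed, if $c=0$, it is at most $p/2$. If $c>0$, it is at most $\frac32c-\sqrt{3\mu}$, and $\mu\ge3c^2$.

It follows that $S-kh=\Phi(U)-(1-\cos\theta)$ is nonconstant and has a global maximum at our point. There $\cD h=r(p-q)$ is real, and \eqref{FlowForce} gives $|D|S=\frac12r(p-q)^2$. Hence
\[
0<|D|(S-kh)=\tfrac12r(p-q)(q_*-q).\qedhere
\]
\end{proof}

\begin{definition}
A fast trough of a nonconstant wave is a horizontal point where $p<0$ and $q<q_*$.
\end{definition}

At a fast trough, Lemma \ref{l:Gap} gives $q<p$. Thus $q^2>pq_*=2g(b-U)$, and we obtain
\begin{equation}\label{Fast}
\kappa>0,\qquad q<-2g\qquad\text{at every fast trough}.
\end{equation}
In particular $\theta_\alpha>0$ there. So a fast trough persists, and is locally unique, under perturbations that are locally small in $C^1$ for $\theta$ and in $C^0$ for $U$ and $q$.

\begin{proposition}\label{p:Count}
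The number of fast troughs is finite and locally constant on the set of solitary waves $(g,U)\in(0,\infty)\times H^2$.
\end{proposition}

\begin{proof}
Let $(g_n,U_n)\to(g,U)$ be solitary waves. Then $q_n\to q$ uniformly, and by \eqref{Bernoulli}, $\theta_n\to\theta$ in $C^1$. Since $q\to c\ge0$ at infinity, \eqref{Fast} confines the fast troughs to a bounded set. It remains to show that a limit of fast troughs is a fast trough.

Such a limit is a horizontal point with $p\le0$, $q\le-2g$ and $pq\ge2g(b-U)$. In particular $U\not\equiv0$. If $p=0$, then $U=b$ is a maximum, so $\kappa\le0$, and \eqref{Bernoulli} gives the contradiction $q=0$. So $p<0$ and $q\le q_*$. Lemma \ref{l:Gap} excludes equality.
\end{proof}

\begin{lemma}\label{l:Lowest}
Suppose that a nonconstant univalent wave attains its infimum, and that $\min U<-\frac52c$. Then the minimum is attained at a fast trough.
\end{lemma}

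\begin{proof}
The map $Z$ is proper on $\overline\HH$, since $Z'$ is bounded and $|Z'-1|\le\frac12$ at large depth. So $\partial\Omega=Z(\R)$, and $\Omega$ contains the half-plane $\{y<\min U\}$. Approach a lowest point of $Z(\R)$ vertically from below. The preimages accumulate at a real point where $U$ is minimal and $Z'>0$. This point is horizontal, and $p<0$ there.

Since $\Psi$ is convex and symmetric about $-c$, and $\min U<-2c-b$, the function $h$ has a global maximum at this point. Hence $r(p-q)=|D|h>0$. Lemma \ref{l:Gap} now gives $q<q_*$.
\end{proof}

Let $\cS$ be the set of pairs $(g,U)$ such that $U$ is an even embedded solitary wave with exactly one fast trough. By symmetry, this trough is at $\alpha=0$. We write $\eta=-\min U$ for the depth of the wave.

\begin{lemma}\label{l:Depth}
Let $(g,U)\in\cS$. Then $\eta\le3(g+c)$, and $U(0)=-\eta$ if $\eta>\frac52c$. If $g\le\frac13$, then $|\theta|<\frac\pi2$ and $|\theta|\le Cg^{3/2}$.
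\end{lemma}

\begin{proof}
By symmetry, $Z'>0$ and $\cD h=h_\beta$ on the imaginary axis. So \eqref{FlowForce} gives
\begin{equation}\label{Axis}
G(U(0))=S(0)=\frac12\int_0^\infty\frac{h_\beta(-is)^2}{Z'(-is)}\,ds\ge0.
\end{equation}
Thus $U(0)\ge-3(g+c)$. The first two claims follow from Lemma \ref{l:Lowest}. Finally $\frac g2(b+\eta)^2\le\frac{169}8g^3$, which is less than one for $g\le\frac13$. So Lemma \ref{l:Slope} applies.
\end{proof}

\section{The small-amplitude limit}\label{s:Small}

For small $g$, the number $a=g+c$ equals $g$ if $c_0=0$, and $2g$ otherwise. We rescale
\[
U(\alpha)=-2a\,u(\xi),\qquad\xi=\sqrt a\,\alpha,\qquad\delta=a^{3/2}.
\]
In the new variable $Z'=1-2\delta\cD u$, and \eqref{Babenko} becomes
\begin{equation}\label{KdV}
u-u_{\xi\xi}-u^2=\delta\,\mathcal R(\delta,u).
\end{equation}
On each bounded set of $H^2$, the map $\mathcal R$ is smooth into $L^2$ for $\delta$ near zero. If $\|u\|_{C^2}\le C$ and $\delta$ is small, then $\|\mathcal R(\delta,u)\|_{L^2}\le C\|u\|_{H^2}$. At $\delta=0$ we have the solution $\bar u=\frac32\sech^2(\xi/2)$. The Fredholm operator $1-\partial_\xi^2-2\bar u$ has index zero, and its kernel is spanned by the odd function $\bar u_\xi$. So it is invertible on even functions.

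\begin{proposition}\label{p:Small}
For every sufficiently small $g$ there is exactly one $U$ with $(g,U)\in\cS$. It depends continuously on $g$, the linearization of \eqref{Babenko} at $U$ is invertible on even functions, and $u\to\bar u$ in $H^2$ as $g\to0$.
\end{proposition}

\begin{proof}
In the variable $\xi$, the definition of $q$ and \eqref{Bernoulli} read
\begin{equation}\label{ScaledQ}
\frac qa=\Big(\frac ca-2u\Big)\cos\theta-\frac\delta r|D|\frac h{a^2},\qquad
\frac{\theta_\xi}\delta=r\Big(\frac{g(U-b)}{a^2}+\frac{q^2}{2a^2}\Big),
\end{equation}
where $h/a^2=2u^2-2cu/a$.

\emph{Existence.} The implicit function theorem gives a locally unique, nondegenerate even solution $u$ of \eqref{KdV}, which tends to $\bar u$ in $H^2$. Its surface is a graph. By \eqref{ScaledQ}, $(q-p)/a\to0$ uniformly and $\theta/\delta\to-2\bar u_\xi$ in $C^1$. We record two facts, which hold whenever $u$ is bounded and $(q-p)/a\to0$.
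\begin{enumerate}
\item[(i)] At a fast trough, $q/a<-1$ by \eqref{Fast}. Hence $u\ge\frac12-o(1)$ there.
\item[(ii)] A horizontal point where $u=\frac32+o(1)$ is a fast trough. Indeed, there $p/a\to c/a-3<0$ and $p(p-q_*)/a^2=2G'(U)/a^2\to3$.
\end{enumerate}
It follows that the origin is the only fast trough.

\emph{Uniqueness.} Take any sequence in $\cS$ with $g\to0$. It suffices to prove that $u\to\bar u$ in $H^2$. By Lemma \ref{l:Depth}, $|u|\le\frac32$, and the holomorphic function $f=\delta^{-1}\log Z'$ satisfies $|\Im f|\le C$. By \eqref{Kernel}, $|f|\le C$ at depth one in the new variable. For a small fixed $\epsilon$, we have $e^{\pm\epsilon\Re f}\le2\Re e^{\pm\epsilon f}$. The Poisson formula then gives $P_1*e^{\epsilon|f|}\le C$.

Hence, for each finite $j$ and for small $\delta$, the functions $r^{\pm1}$ and $\cD u$ are bounded in $L^j$, uniformly on unit intervals. The same is then true of $|D|(h/a^2)$ and, by \eqref{ScaledQ}, of $\Im f_\xi$. So $f$ is bounded in $C^{0,1/2}$. Iterating \eqref{ScaledQ} with Schauder estimates bounds $u$ in every $C^k$. In particular $(q-p)/a\to0$ uniformly.

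In the original variables we now have $|\cD h(\alpha-is)|\le Ca^{5/2}/(1+\sqrt a\,s)$ and $|Z'|\ge\frac12$. By \eqref{FlowForce}, $S=O(a^{9/2})$. On the other hand,
\[
S=2a^3\big(u^2-\tfrac23u^3-u_\xi^2+o(1)\big).
\]
So every local limit of translates of $u$ solves $u_{\xi\xi}=u-u^2$ and $u_\xi^2=u^2-\frac23u^3$. It is either zero or a translate of $\bar u$.

If the translations tend to infinity, the limit is zero, since otherwise (ii) would produce a second fast trough. Without translation, the limit is even, and it is nonzero by (i). Therefore $v=u-\bar u\to0$ uniformly. Finally, \eqref{KdV} gives $(1-\partial_\xi^2-2\bar u)v=v^2+\delta\mathcal R$. Hence $\|v\|_{H^2}\le o(1)\|v\|_{H^2}+C\delta$, and $v\to0$ in $H^2$.
\end{proof}

\section{The range of parameters and compactness}\label{s:Compact}

\subsection{An upper bound for gravity}

\begin{proposition}\label{p:Large}
The parameter $g$ is bounded on $\cS$.
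\end{proposition}

\begin{proof}
Suppose that $g\to\infty$ along a sequence in $\cS$. We pass to subsequences without comment. If $g\eta^2$ is bounded, we rescale by \eqref{Scaling} with $l=g^{-1/2}$ and $v=g^{1/4}$. Then Theorem \ref{t:Apriori} applies with a fixed $M$. In the original units it gives $|q|\le Cg^{1/4}$, which contradicts $q(0)<-2g$.

So $g\eta^2\to\infty$. Now we rescale with $l=\eta$ and $v=\sqrt{g\eta}$, and keep the same letters for the new quantities. By Lemma \ref{l:Depth},
\[
g=1,\quad\sigma\to0,\quad c\to0,\quad\gamma^2\to\nu\in[0,3],\quad\min U=-1,\quad\sup U\to0.
\]

\emph{Case 1: $\nu<3$.} There is a fixed $\epsilon>0$ with $\epsilon U^2\le G(U)\le S+2\sigma$ on $\R$. The function $m(s)=\sup_\alpha P_s*U^2(\alpha)$ is nonincreasing, and $(P_t*|h|)^2\le Cm(t)$. So \eqref{SDecay} gives
\[
\epsilon\,m(s)\le2\sigma+Cm(s)/s,\qquad s\ge2.
\]
Hence $m(s)\to0$ for some fixed large $s$.

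Let $z_0$ be a lowest point of $\Gamma$. The harmonic extension of $U^2$, viewed on $\Omega$, is positive, and it is at least $\frac14$ on $\Gamma\cap B_{1/2}(z_0)$. By Beurling's estimate, it is at least $\frac18$ at a fixed small distance below $z_0$. By Harnack's inequality in $\{y<-1\}$, it has a fixed positive lower bound at $z_0-is$. The preimage of this point has $\beta\le-s$. This contradicts $m(s)\to0$.

\emph{Case 2: $\nu=3$.} In the original units $\eta\sim3g$, so Lemma \ref{l:Depth} gives $U(0)=-1$. Thus $S(0)=G(-1)\to0$. Since $\int_0^sZ'(-it)\,dt\le s$, the identity \eqref{Axis} and Cauchy-Schwarz give
\[
|h(-is)-\Psi(-1)|^2\le2sS(0)\to0
\]
for each fixed $s$. So $P_s*U^2(0)\to1$, and $U\to-1$ in the measure $P_s\,d\alpha$. Consequently
\begin{equation}\label{Half}
\int P_s\,G'(U)\,d\alpha\to-1+\tfrac32=\tfrac12.
\end{equation}

We now integrate \eqref{BabenkoD} against $P_s$. The right side gives $O(1/s)$, because $\|\partial_\alpha P_s\|_{L^1}+\||D|P_s\|_{L^1}\le C/s$. After symmetrization, the integral term gives
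\[
\frac1{4\pi}\iint\frac{d^2}{(\alpha-\alpha')^2}\Big(P_s(\alpha)+P_s(\alpha')+\frac{\gamma^2d}3\big(P_s(\alpha)-P_s(\alpha')\big)\Big)\,d\alpha\,d\alpha'.
\]
The region $|\alpha-\alpha'|>s$ contributes $O(1/s)$. In the remaining region, $P_s(\alpha)/P_s(\alpha')\in[\frac13,3]$ and $|\gamma^2d/3|\le2$, so the integrand is nonnegative. Hence $\int P_s\,G'(U)\,d\alpha\le C/s$. For large $s$ this contradicts \eqref{Half}.
\end{proof}

\subsection{Compactness}

\begin{proposition}\label{p:Compact}
Let $\bar g>0$. Every sequence in $\cS\cap\{g\ge\bar g\}$ has a subsequence that converges in $\R\times H^2$ to a solitary wave.
\end{proposition}

\begin{proof}
Let $(g_n,U_n)$ be the sequence. By Proposition \ref{p:Large}, we may assume that $(g_n,c_n)\to(g,c)$. By Lemma \ref{l:Depth}, the bounds of Theorem \ref{t:Apriori} hold uniformly.

\emph{Step 1: the tails are shallow.} We claim that
\[
m:=\lim_{R\to\infty}\ \sup_n\ \sup_{|\alpha|\ge R}\big(-U_n(\alpha)\big)\le\tfrac52c.
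\]
Otherwise, along a subsequence there are $\alpha_n\to\infty$ such that $U_n(\cdot+\alpha_n)$ converges to a limit wave with minimum $-m<-\frac52c$. If this wave is constant, then \eqref{Bernoulli} gives $G'(-m)=0$ and \eqref{SDecay} gives $G(-m)=0$. This is impossible for $m\ne0$. So it has a fast trough by Lemma \ref{l:Lowest}. This trough persists, and gives $U_n$ a second fast trough at a bounded distance from $\alpha_n$. That contradicts the definition of $\cS$.

\emph{Step 2: a coercive inequality.} Let $U$ be a univalent solitary wave that satisfies our uniform bounds. For $\eta_0>0$, let $E=\{U<-\eta_0\}$ and $\tilde U=\max\{U,-\eta_0\}$. Unlabeled norms are in $L^2$, and $\phi$ and $K$ are as in Lemma \ref{l:Energy}. We have
\begin{gather*}
\int U^3\ge-\eta_0\|U\|^2-C|E|,\qquad\int U^2|D|U\ge-2\eta_0K-C|E|,\\
K\le\sqrt2\,\|\phi\|\|U\|+\tfrac12(\eta_0+b)\|\phi\|^2+C|E|.
\end{gather*}
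For the second bound, note that $\tilde U^2+2\eta_0\tilde U$ is a nondecreasing function of $U$. So its integral against $|D|U$ is nonnegative by \eqref{Kernel}. For the third, write $|D|U=\Re(2\phi+\phi^2)$. Since $\int\phi^2=0$, we have $\|\Re\phi\|=\|\phi\|/\sqrt2$, and we may subtract the constant $\frac12(b-\eta_0)$ from $U$ in $\int U\Re\phi^2$.

By Lemma \ref{l:Energy}, we may replace $g$ in \eqref{Energy} by any $g'\in(0,g]$. With $k=c^2+3g'\eta_0$, we obtain
\begin{equation}\label{Coercive}
\Big(1-\frac k2(\eta_0+b)\Big)\|\phi\|^2-\sqrt2\,k\|\phi\|\|U\|+\Big(\frac32g'+\frac32c-\frac23\eta_0\Big)\|U\|^2\le C|E|.
\end{equation}
We examine this quadratic form at $\eta_0=\frac52c$. If $c_0=0$, we take $g'=g$, and it is positive definite. If $c_0>0$, we take $g'=c/3$. Then $k=\frac72c^2$, and the form is at least
\[
\Big(1-\frac{21}4c^3\Big)\|\phi\|^2-\frac7{\sqrt2}c^2\|\phi\|\|U\|+\frac c3\|U\|^2.
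\]
This is positive definite for $0<c^3<\frac8{189}$, and we have $c^3\le\frac1{27}=\frac7{189}$. In both cases we can fix $\eta_0$ slightly larger than $\frac52c$ so that the form is uniformly positive definite for parameters near $(g,c)$.

\emph{Step 3: convergence.} By Step 1, the sets $\{U_n<-\eta_0\}$ lie in a fixed bounded interval. So \eqref{Coercive} bounds $U_n$ and $Z_n'-1=\phi_n(2+\phi_n)$ in $L^2$. Then $q_n-c_n$ is bounded in $L^2$, and by \eqref{Bernoulli} so is $\partial_\alpha\theta_n$. Hence $U_n$ is bounded in $H^2$.

Any limit wave obtained from translations $|\alpha_n|\to\infty$ is therefore a univalent solitary wave. By Step 1 it has $E=\emptyset$, so it vanishes by \eqref{Coercive}. It follows that a subsequence of $U_n$ converges uniformly on $\R$. By interpolation, so do $\cD U_n$, $\cD(U_n^2)$ and their derivatives. Thus $U_n$, $\cD U_n$, $\partial_\alpha\cD U_n$ and $\cD(U_n^2)$ are bounded in $L^2$ and converge in $L^\infty$, so they converge in $L^4$.

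Write \eqref{Babenko} as $L(D)U_n=\mathcal N(U_n)$. Up to Hilbert transforms and uniformly convergent coefficients, each term of $\mathcal N(U_n)$ is a product of real or imaginary parts of two of these four functions. So $\mathcal N(U_n)$ converges in $L^2$. Since $c^4<4(g+c)$, the operator $L(D)$ is invertible, and $U_n$ converges in $H^2$. The bound $|Z_n'|\ge1/C$ passes to the limit.
\end{proof}

\section{Continuation to a touching wave}\label{s:Global}

Let $\mathcal O$ be the open set of even $U\in H^2$ with $Z'\ne0$ on $\overline\HH$. Let $\cF(g,U)$ be the left side of \eqref{Babenko}, with the parameters \eqref{Parameters}. It maps $(0,\infty)\times\mathcal O$ into the even functions in $L^2$.

\begin{lemma}\label{l:Fredholm}
The derivative $d_U\cF$ is Fredholm of index zero everywhere. The zero set of $\cF$ is locally path connected.
\end{lemma}

\begin{proof}
The variation of $\theta$ in the direction $V$ is $\dot\theta=r^{-1}(\cos\theta\,V_\alpha-\sin\theta\,|D|V)$. The variation of the capillary terms is $-(\cos\theta\,\dot\theta)_\alpha-|D|(\sin\theta\,\dot\theta)$. The commutator of the Hilbert transform with an $H^1$ function is compact on $H^1$, as one sees by approximation with rational functions. Multiplication by an $L^2$ function is compact from $H^1$ to $L^2$. So, up to compact operators, this variation is
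\[
-r^{-1}\big(\cos^2\theta\,V_{\alpha\alpha}-\sin^2\theta\,|D|^2V\big)=-r^{-1}V_{\alpha\alpha}.
\]
The variations of the other nonlinear terms are compact. Hence $d_U\cF$ is a compact perturbation of the invertible operator $r^{-1}L(D)$.

The left side of \eqref{Babenko} is real analytic in $(g,c,U)$, because $H^1$ is an algebra. By Lyapunov-Schmidt reduction, the zero set of $\cF$ is locally homeomorphic to a finite-dimensional semianalytic set. Such sets can be triangulated \cite{Loj}, so they are locally path connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Main}]
Fix $\bar g>0$ so small that Proposition \ref{p:Small} applies for all $g\le\bar g$, and let $(\bar g,\bar U)\in\cS$. Let $\mathcal C$ be the connected component of this point in $\cF^{-1}(0)\cap\{g\ge\bar g\}$. By Lemma \ref{l:Fredholm}, it is path connected, and it is open and closed in that set. By Proposition \ref{p:Count}, every wave in $\mathcal C$ has exactly one fast trough.

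Suppose that every wave in $\mathcal C$ is embedded, so that $\mathcal C\subset\cS$. Then $\mathcal C$ is compact by Proposition \ref{p:Compact}. By Proposition \ref{p:Small}, it meets $\{g=\bar g\}$ in one point only, where $d_U\cF$ is invertible.

This is impossible, by the usual parity argument. Choose a smooth one-to-one parametrization of the broken line $c=\min\{c_0,g\}$, so that $\cF$ becomes a smooth Fredholm map of index one. Such maps are locally proper, and their regular values are dense \cite{Smale}. So $\mathcal C$ has a neighborhood $\mathcal V$ in $\{g\ge\bar g\}$ on whose closure $\cF$ is proper and has no other zeros. For a small regular value $f$, the set $\cF^{-1}(f)\cap\mathcal V$ is then a compact one-dimensional manifold with exactly one boundary point. No such manifold exists.

Hence $\mathcal C$ contains a wave that is not embedded. Join it to $(\bar g,\bar U)$ by a path in $\mathcal C$. Being embedded is an open condition on $\mathcal O$, so there is a first wave on this path that is not embedded. We stop the path there, and precede it by the curve of Proposition \ref{p:Small} for $0<g\le\bar g$. This defines $(g_\tau,U_\tau)$ and gives (1).

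By Hurwitz's theorem $U_1$ is univalent, so it is touching. The pairs $\alpha_1<\alpha_2$ with $Z(\alpha_1)=Z(\alpha_2)$ form a compact set. At each of them the two tangents are opposite, since small half-disks around $\alpha_1$ and $\alpha_2$ have disjoint images. Choose a pair with $\alpha_2-\alpha_1$ minimal. Then $Z([\alpha_1,\alpha_2])$ is a Jordan curve. The domain $\Omega$ is connected, unbounded and disjoint from this curve, so it does not meet the interior of the curve. This interior is the bubble in (3).

On this closed curve $X_\alpha<0$ somewhere. The same then holds for $\tau$ close to $1$, which proves (2). Finally, an embedded overhanging wave on the path lies in $\cS$, so it has $g>\frac13\ge c_0$ by Lemma \ref{l:Depth}. Its velocity is therefore $c_0$, and by continuity so is that of $U_1$. This proves (4).
\end{proof}

\end{document}
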